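\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\tail}{\mathsf{tail}}
\newcommand{\heavy}{\mathrm{heavy}}
\newcommand{\susp}{\mathrm{suspect}}
\newcommand{\Coin}{\mathtt{Coin}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Cubic Robustness: Optimal Linear Sketches\\ for Adaptive Heavy Hitters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the recovery of $\ell_2$-heavy hitters, with parameter $k$, from a fixed linear sketch when inputs may depend on earlier outputs. Suppose that each key is nearly heavy in at most $L$ inputs, that there are at most $R$ such occurrences in total, and that they lie in at most $N\le R$ inputs. Cohen, Lyu, Nelson, Sarl\'os, Shechner and Stemmer showed that $\Ot(k\sqrt L+\sqrt{kR})$ measurements suffice. We show that the optimal number is
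\[
\widetilde\Theta\bigl(k+\sqrt{kL}+(kR)^{1/3}+\sqrt N\bigr),
\]
and that the last term disappears when the norm of the tail is roughly known. Thus the total number of reports that a sketch can support is cubic in its size. The lower bound holds for every linear sketch and every estimator.
\end{abstract}

\section{Introduction}

A linear sketch represents a vector $v\in\R^n$ by $Av$, where $A$ is a random $d\times n$ matrix. A key $i$ is a \emph{heavy hitter} if $v[i]^2>\frac1k\|v_{\tail[k]}\|_2^2$, where $v_{\tail[k]}$ is $v$ without its $k$ entries of largest magnitude. \texttt{CountSketch}~\cite{CCF} finds the heavy hitters with $d=O(k\log n)$, provided that $v$ is independent of $A$.

This independence is lost when one matrix serves many inputs and the outputs influence later inputs. We model the situation by a game. The matrix $A$ is drawn once and is given only to an estimator, which may be randomized and keep state. Then, in each round $q\in[m]$:
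\begin{itemize}
\item An analyst, who has seen all earlier outputs, picks $v_q\in\R^n$.
\item The estimator receives $Av_q$ and outputs a set $K_q$ of keys.
\end{itemize}
The set $K_q$ should contain every heavy hitter and should consist of \emph{suspects}, which are keys that are heavy when $k$ is increased by a constant factor.

The generic method of Hassidim et al.~\cite{HKMMS} gives $d=\Ot(k^{3/2}\sqrt m)$. Cohen et al.~\cite{CLNSSS} reduced this to $\Ot(k\sqrt m)$. Their main theorem is finer, in that it charges only for suspects. If each key is a suspect at most $L$ times, and there are at most $R$ such occurrences overall, then \cite[Theorem~4.1]{CLNSSS} gives\footnote{The parameter $\lambda$ is printed in \cite{CLNSSS} as a minimum of two quantities. The proof there uses a bound on both, so we read it as a maximum. Our lower bound shows that a bound on $L$ alone cannot suffice.}
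\begin{equation}\label{eq:old}
d=\Ot(k\sqrt\lambda)=\Ot\bigl(k\sqrt L+\sqrt{kR}\bigr),\qquad \lambda=\max\{L,R/k\},
\end{equation}
with only polylogarithmic dependence on $m$. We know of no published improvement of \eqref{eq:old}.

\begin{question}
How many measurements are needed, as a function of how often keys are suspects?
\end{question}

\subsection{Our Contributions}

We answer this question up to polylogarithmic factors. Let $N$ bound the number of inputs that have a suspect. Call the game \emph{calibrated} if each input comes with a rough value of its tail norm.
\begin{enumerate}
\item We construct a sketch of size $\Ot(k+\sqrt{kL}+(kR)^{1/3}+\sqrt N)$ with an estimator that reports both keys and weights (Theorem~\ref{thm:upper}). The calibrated game does not need the term $\sqrt N$.
\item We show that each of the four terms is necessary, for every linear sketch and every estimator (Theorem~\ref{thm:lower}).
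\item For the calibrated game we give a stable estimator, which charges a key only when its weight changes noticeably (Theorem~\ref{thm:stable}).
\end{enumerate}
The table compares the bounds, omitting polylogarithmic factors.
\begin{center}
\begin{tabular}{lll}
\toprule
Input sequence & \cite{CLNSSS} & This paper\\
\midrule
general & $k\sqrt L+\sqrt{kR}$ & $k+\sqrt{kL}+(kR)^{1/3}+\sqrt N$\\
only $\lambda$ is bounded & $k\sqrt\lambda$ & $k+\sqrt{k\lambda}$\\
$m$ inputs, $L\le k$ & $k\sqrt m$ & $k+(k^2m)^{1/3}+\sqrt m$\\
$m$ inputs, $L\le k$, calibrated & $k\sqrt m$ & $k+(k^2m)^{1/3}$\\
\bottomrule
\end{tabular}
\end{center}
So a quadratic limit applies to repeated reports of one key and to repeated estimation of the tail norm. The total number of reports can be as large as $d^3/k$, up to polylogarithmic factors.

\subsubsection{Our robust sketch}

We start from the hierarchy that Gribelyuk et al.~\cite{GLL} introduced for statistical queries and norm estimation. It uses several independent sketches, called levels. The first level supplies the answers. Neighboring levels are compared, and an online learner corrects them when they disagree. Corrections become rarer at each level, so the last level stays reliable.

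The analysis in \cite{GLL} keeps every level differentially private. We cannot afford that: in the cubic regime a level with $D$ rows may reveal order $D^2$ bits. We instead bound mutual information by a leave-one-out argument, following Feldman and Steinke~\cite{FS}. Two difficulties arise.

\paragraph{First challenge.} Each key has its own learner. Bounding each learner separately by the total leakage would charge the same information once for every key. We prove a single inequality for all keys together (Lemma~\ref{lem:corr}). It shows that the corrections of all keys share one information budget.

\paragraph{Second challenge.} An analyst who has learned many more than $D$ bits may find a unit vector whose sketch is very long. Such a vector disturbs the estimates of all keys at once. When we detect one, we permanently remove its approximate direction from the sketch space. Each removal certifies $\Omega(D)$ bits of leakage (Lemma~\ref{lem:drop}), and we can afford $D/2$ removals. A report leaks about $k/D$ bits, which gives the budget of $D^3/k$ reports.

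\subsubsection{Our attack}

The cubic attack places fresh keys on top of Gaussian noise. After each output it adjusts the noise covariance, in a way that increases the expected log-determinant of the covariance of the \emph{sketched} noise. This quantity can increase by only $O(d\log n)$ in total. The correlation between outputs and noise that drives the attack comes from \cite{CNSS,ACS}. The strategy of reshaping the noise covariance appears in \cite{HW,CS}.

\subsubsection{Related work and scope}

Cohen et al.~\cite{CNSS} showed that quadratically many queries produce an input on which \texttt{CountSketch} is biased. This does not rule out an estimator that compensates for the bias. For $(1\pm\varepsilon)$ norm estimation, the attack of Cohen and Stemmer~\cite{CS} and the sketch of \cite{GLL} give the size $\widetilde\Theta(\varepsilon^{-2}+\sqrt m/\varepsilon)$. Our terms $\sqrt{kL}$ and $\sqrt N$ are analogues of that bound. On streams, where an algorithm may draw new sketches as it runs, robust heavy hitters need only polylogarithmic dependence on the stream length~\cite{GLWYZ}. That option is not available with a fixed matrix.

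We optimize the number of measurements. Our matrix is dense and fully random, and our estimator stores it together with $\mathrm{poly}(d)$ further numbers. The sketch of \cite{CLNSSS} is sparse and uses limited independence. We also pay a polylogarithmic factor in the dynamic range of the inputs. Finally, the stable estimator of \cite{CLNSSS} pays only when a key enters or leaves the output, whereas ours also pays when a reported weight moves. We do not determine the optimal size for that flip number.

\section{Preliminaries}

We write $\|\cdot\|$ for the Euclidean norm and $e_i$ for the $i$th unit vector. Let $\nu_s(v)=\|v_{\tail[s]}\|/\sqrt s$ and $\kappa=10^4$.

\begin{definition}[heavy keys and suspects]
Let $\heavy(v)=\{i:|v[i]|>\nu_k(v)\}$ and $\susp(v)=\{i:|v[i]|>\nu_{\kappa k}(v)\}$. An output $K$ is \emph{correct} if $\heavy(v)\subseteq K\subseteq\susp(v)$.
\end{definition}

There are at most $2\kappa k$ suspects. In \cite{CLNSSS} suspects are defined through sign alignment. By Corollary~3.2 there, our suspects are suspects in that sense for the parameter $\kappa k$, so the comparison with \eqref{eq:old} loses only a constant factor in $k$.

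\begin{definition}[bounded sequences]
Fix $U\ge2$. A sequence of inputs is \emph{$(L,R,N)$-bounded} if:
\begin{itemize}
\item each key is a suspect of at most $L$ inputs, $\sum_q|\susp(v_q)|\le R$, and at most $N$ inputs have a suspect;
\item each input has norm at most $U$, and its heavy hitters have magnitude at least $1/U$.
\end{itemize}
\end{definition}

\begin{definition}[valid scale]
A number $\rho$ is a \emph{valid scale} for $v$ if
\[
\max\{\nu_{\kappa k}(v),\tfrac1{4U}\}\le\rho\le\max\{\tfrac12\nu_k(v),\tfrac1{4U}\}.
\]
In the \emph{calibrated} game the analyst supplies a number $\rho_q$ with each input, and boundedness also requires that each $\rho_q$ be valid for $v_q$.
\end{definition}

Since $\nu_{\kappa k}\le\nu_k/100$, an estimate of $\|v_{\tail[k]}\|$ within a factor of $7$ yields a valid scale. The notation $\Ot$ hides factors polynomial in $\log(nmU/\beta)$, where $\beta\le1/2$ is the failure probability. The letters $c$ and $C$ denote positive absolute constants, which may change between occurrences.

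\section{Robust Estimators}

Our main result is the following pair of theorems.

\begin{theorem}\label{thm:upper}
For all $n,k,m,L,R,N,U,\beta$ there are a random $d\times n$ matrix with
\[
d=\Ot\bigl(k+\sqrt{kL}+(kR)^{1/3}+\sqrt N\bigr)
\]
and an estimator with the following guarantee. For every analyst, with probability at least $1-\beta$, the output $K_q$ is correct for every $q\le m$ such that $(v_1,\dots,v_q)$ is $(L,R,N)$-bounded. For these $q$ the estimator also returns a vector $\hat v_q$ with support $K_q$ and $\|v_q-\hat v_q\|_\infty\le\max\{\nu_k(v_q),\frac1{2U}\}$. In the calibrated game the term $\sqrt N$ can be omitted.
\end{theorem}

\begin{theorem}\label{thm:lower}
Let $1\le L\le N\le R\le kN$, $m\ge N$, and $U\ge n\ge(CkR)^3$. Suppose that a random $d\times n$ matrix and an estimator meet the guarantee of Theorem~\ref{thm:upper} for the sets $K_q$, with $\beta=0.1$. Then
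\[
d=\Omega\Bigl(k\log n+\sqrt{kL}+\frac{(kR)^{1/3}}{\log^{4/3}n}+\sqrt N\Bigr).
\]
The first three terms are necessary in the calibrated game as well.
\end{theorem}

The actual counts of any sequence satisfy $L\le N\le R\le2\kappa kN$. So Theorem~\ref{thm:lower} covers all budgets, up to a constant factor in $R$.

\subsection{The Coordinate Monitor}

Our main component plays the role that \texttt{ThresholdMonitor}~\cite{KMS} plays in \cite{CLNSSS}. A \emph{call} $(x,i,\tau)$ consists of a vector $x$, given through its sketch, a key $i$, and a threshold $\tau\in\R$. The answer $\top$ is \emph{wrong} if $x[i]<\tau-\varepsilon$, and the answer $\bot$ is wrong if $x[i]>\tau+\varepsilon$.

An adaptive caller is \emph{legal} if it makes at most $T$ calls, always has $\|x\|\le1$, and stops once it has received $L$ answers $\top$ for one key or $R$ answers $\top$ in total. We may assume $L,R\le T$.

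\begin{theorem}\label{thm:monitor}
For $\varepsilon\in(0,1)$ there is a monitor that uses
\[
\bigl(\varepsilon^{-2}+\sqrt L/\varepsilon+(R/\varepsilon^2)^{1/3}\bigr)\cdot\mathrm{polylog}\bigl(T/(\varepsilon\beta)\bigr)
\]
measurements and, against any legal caller, gives no wrong answer with probability at least $1-\beta$.
\end{theorem}

We use the parameters
\[
J=\Bigl\lceil C_2\ln\frac{T}{\varepsilon\beta}\Bigr\rceil,\qquad \alpha=\frac{\varepsilon}{8J},\qquad\sigma=\frac\alpha J,\qquad B=800,\qquad\gamma=\frac{\alpha}{2B},
\]
and let $D$ be the least even integer with
\begin{equation}\label{eq:D}
D\ge C_1\Bigl(\frac{1}{\alpha\sigma}+\frac{\sqrt L}{\sigma}+\Bigl(\frac R{\sigma^2}\Bigr)^{1/3}\Bigr).
\end{equation}
The constant $C_1$ is chosen sufficiently large, and then $C_2$ is.

The sketch has $J$ levels $A_1,\dots,A_J\in\R^{D\times n}$ with independent $\cN(0,1/D)$ entries. Level $j$ keeps an orthogonal projection $P_j$ of $\R^D$, initially the identity. All the projections always have the same rank, which we write as $\pi D$. Put
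\[
\ip px_j=\ip{P_jA_jp}{P_jA_jx},\qquad \|x\|_j=\|P_jA_jx\|.
\]
For each $j<J$ and key $i$ there is a vector $r_{j,i}\in\R^n$, initially $0$. It is always a linear combination of the vectors in calls so far, so the monitor can maintain its sketch. During a call $(x,i,\tau)$, the \emph{disagreement} between levels $j$ and $j+1$ is the current value of
\[
\delta_j=\ip{e_i-r_{j,i}}x_j-\ip{e_i+r_{j,i}}x_{j+1}.
\]
All tests are randomized. Let $\bar\phi(t)=e^t/(1+e^t)$. A fresh coin $\Coin(t)$ \emph{fires} with probability $\phi(t)$, where $\phi(t)=0$ for $t<-J$, $\phi(t)=1$ for $t>J$, and $\phi(t)=\bar\phi(t)$ otherwise.

\begin{center}\fbox{\parbox{0.95\linewidth}{
\textbf{Algorithm 1: one copy of the monitor, on a call $(x,i,\tau)$}
\begin{enumerate}
\item For each $j\in[J]$ and $z\in\{x,e_i\}$: while $\Coin\bigl(J\ln(e\|z\|_j^2/B)\bigr)$ fires, perform a \emph{drop triggered by level $j$}:
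\begin{enumerate}
\item Let $y=P_jA_jz/\|z\|_j$. Draw $g\sim\cN(0,P_j/D)$ and set $\omega_j=(y+g)/\|y+g\|$.
\item For $j'\ne j$, let $\omega_{j'}$ be a uniformly random unit vector in the range of $P_{j'}$.
\item For all $j'\in[J]$, set $P_{j'}\gets P_{j'}-\omega_{j'}\omega_{j'}^\top$.
\end{enumerate}
\item For each $j<J$, repeat the following pass until no coin fires in it:
\begin{quote}
For $s=+1,-1$: if $\Coin((s\delta_j-2\alpha)/\sigma)$ fires, make the \emph{correction} $r_{j,i}\gets r_{j,i}+s\gamma x$.
\end{quote}
\item Let $f=\ip{e_i}x_J+\sum_{j<J}\delta_j$. Answer $\top$ if $\Coin((f-\pi\tau)/\sigma)$ fires, and $\bot$ otherwise.
\end{enumerate}
The copy \emph{expires} as soon as it has made $D/2$ drops or $D^2$ corrections in total.
}}\end{center}

The monitor consists of $J$ independent copies, so it has $J^2D$ rows. When a copy expires, the pending call and later calls go to the next copy. If all copies have expired, the monitor answers $\bot$.

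\subsection{The Robust Threshold Estimator}

Let $S=\lceil\log_2(4U^2)\rceil$. The estimator uses a monitor with accuracy $\varepsilon=1/(24\sqrt{\kappa k})$, with $T=2nm(S+1)$, and with limits $L'=(S+1)L+1$ and $R'=(S+1)R+1$. It also needs a scale $\rho$ for each input. In the calibrated game the scale is given. Section~\ref{sec:scale} shows how to compute it otherwise.

\begin{center}\fbox{\parbox{0.95\linewidth}{
\textbf{Algorithm 2: the estimator, on the sketch of $v$ and a scale $\rho$}
\begin{enumerate}
\item Set $\hat v\gets0$.
\item For $h=2^S\rho,\,2^{S-1}\rho,\dots,\rho$, run the following \emph{stage}:
\begin{enumerate}
\item Compute the sketch of $x=(v-\hat v)/(6h\sqrt{\kappa k})$.
\item For each $i\in[n]$ and $s=\pm1$, call the monitor on $(sx,i,6\varepsilon)$. If it answers $\top$, add $2sh$ to $\hat v[i]$.
\end{enumerate}
\item Return $\hat v$ and its support $K$.
\end{enumerate}
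}}\end{center}

\section{Proofs for the coordinate monitor}

We analyze one copy, up to its expiry, and fix the randomness of the caller. The \emph{transcript} $\Pi$ lists the outcomes of all coins and all the vectors $\omega_j$. It determines the calls, the projections, and the vectors $r_{j,i}$ at all times.

\subsection{Tools from Information Theory}

For a random variable $X$, the \emph{decoupled law} draws $X$ and $\Pi$ independently from their marginals. We use two standard facts; see \cite{RZ,FS} for their use in adaptive data analysis.
\begin{itemize}
\item[(I1)] If $Z=Z(X,\Pi)$ is integrable and $\E e^Z\le1$ under the decoupled law, then $\E Z\le I(X;\Pi)$ under the true law (Donsker--Varadhan). The two laws are within total variation distance $\sqrt{I(X;\Pi)}$ (Pinsker).
\item[(I2)] If the variables $X_s$ are independent, then for every index set $\mathcal S$ we have $I(X_{\mathcal S};\Pi)\le\sum_{s\in\mathcal S}I(X_s;\Pi\mid X_{-s})$. Each summand is at most the expected KL divergence between the law of $\Pi$ given $X$ and any law that depends only on $X_{-s}$.
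\end{itemize}

The next lemma shows that a coin leaks in proportion to its probability of firing.

\begin{lemma}\label{lem:coin}
For all real $t,\Delta$,
\[
\mathrm{KL}\bigl(\mathrm{Ber}(\phi(t))\,\|\,\mathrm{Ber}(\bar\phi(t-\Delta))\bigr)\le\bigl(\Delta^2\phi(t)+e^{-J}\bigr)e^{|\Delta|}.
\]
\end{lemma}
\begin{proof}
If $|t|>J$, the divergence is at most $\ln(1+e^{-J+|\Delta|})$. Otherwise it is the remainder at $t-\Delta$ of the first-order expansion of $\ln(1+e^t)$ around $t$. Between these points the second derivative is at most $\bar\phi(t+|\Delta|)\le e^{|\Delta|}\phi(t)$.
\end{proof}

Let $\xi$ be a coordinate of a uniformly random unit vector in dimension $D'\ge D/2$. Then
\begin{equation}\label{eq:sphere}
\E\,\xi^2\le\frac2D,\qquad \E\,e^{D\xi^2/8}\le2,\qquad \E\,(1-\xi^2)^{-2J}=\prod_{a=1}^{2J}\frac{D'-2a}{D'-1-2a}\le2.
\end{equation}
The second bound holds because the even moments of $\xi$ are at most those of $\cN(0,1/D')$. The third uses the Beta distribution of $\xi^2$ and $D\ge C_1J$.

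\subsection{Proof overview and invariants}

Let $X_j$ be the number of drops triggered by level $j$. Let $M_j$ be the number of corrections to the vectors $r_{j,i}$, over all keys. Let $W_j$ be the sum, over all answers $\top$, of the value of $\|r_{j,i}\|_j^2+\|r_{j,i}\|_{j+1}^2$ at the time of the answer, where $i$ is the key of the call. Quantities with an out-of-range index are $0$.

We first bound the leakage of each level by these quantities. We then bound these quantities by the leakage. Together the bounds force the leakage to decay geometrically from level to level.

\begin{lemma}\label{lem:inv}
Let $\Psi_{j,i}=\|e_i-r_{j,i}\|_j^2+\|e_i+r_{j,i}\|_{j+1}^2$. The following always hold.
\begin{enumerate}
\item When level $j$ triggers a drop, $\|z\|_j^2\ge B/e^2$.
\item In Steps 2 and 3, $\|x\|_j^2\le B$, $\|e_i\|_j^2\le B$, and $\Psi_{j,i}\le2B$ for all $j$.
\item A correction of $r_{j,i}$ decreases $\Psi_{j,i}$ by at least $\gamma\alpha$.
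\item In Step 3, $|\delta_j|\le3\alpha$ for all $j<J$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\Coin(t)$ fires then $t\ge-J$, and if it does not then $t\le J$. Drops never increase $\|\cdot\|_j$. This gives items 1 and 4 and the first two bounds of item 2.

At a correction $s\delta_j\ge\alpha$, so $\Psi_{j,i}$ changes by
\[
-2\gamma s\delta_j+\gamma^2(\|x\|_j^2+\|x\|_{j+1}^2)\le-2\gamma\alpha+2B\gamma^2=-\gamma\alpha.
\]
Hence $\Psi_{j,i}$ never increases. It is at most $2B$ after Step 1 of the first call for key $i$.
\end{proof}

\subsection{Bounding the leakage}

Fix a level $j$ and a unit vector $\theta\in\R^D$. We define a simulator that generates a transcript without using the row $\theta^\top A_j$. It runs Algorithm~1 against the caller, with two changes. First, it uses $\bar\phi$ in place of $\phi$. Second, it replaces every occurrence of $P_jA_j$ by
\[
(P_j-\theta'\theta'^\top)A_j,\qquad\text{where }\theta'=P_j\theta/\|P_j\theta\|
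\]
(and $\theta'=0$ if $P_j\theta=0$). Since $(P_j-\theta'\theta'^\top)\theta=0$, the simulator depends on $A_j$ only through $(I-\theta\theta^\top)A_j$.

Let $\ell_j$ be the KL divergence between the true transcript and the simulated one given the matrices, averaged over the matrices and over a uniformly random $\theta$. In any fixed orthonormal basis of $\R^D$, the rows of all levels are independent. Applying (I2) and averaging over a uniformly random basis gives
\begin{equation}\label{eq:MI}
I(A_j;\Pi)\le D\ell_j,\qquad I(A_j,A_{j+1};\Pi)\le D(\ell_j+\ell_{j+1}).
\end{equation}

\begin{lemma}\label{lem:leak}
For every $j\in[J]$,
\[
\ell_j\le4\,\E X_j+\frac{C}{(D\sigma)^2}\Bigl(R\,\one_{j=1}+\E\bigl[M_{j-1}+M_j+W_{j-1}+W_j\bigr]\Bigr)+2^{-J}.
\]
In particular $\ell_j$ is finite.
\end{lemma}
\begin{proof}
By the chain rule, $\ell_j$ is the expected sum of the divergences of the individual steps along the true execution. The true execution is independent of $\theta$. So at each step we may average over $\theta'$, which is uniform on the unit sphere of the range of $P_j$. For a coin, let $t$ be its true argument and $t-\Delta$ its simulated argument.

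\emph{Step 1 at level $j$.} If $\|z\|_j=0$, neither coin fires. Otherwise let $\xi=\ip{\theta'}y$. Then $e^{|\Delta|}=(1-\xi^2)^{-J}$. By Lemma~\ref{lem:coin}, \eqref{eq:sphere}, and $\Delta^2\le e^{|\Delta|}$, the coin costs at most $2\phi(t)+2e^{-J}$.

If the coin fires, the true and simulated vectors $y$ are at squared distance $2-2\sqrt{1-\xi^2}\le2\xi^2$. Hence $y+g$, and therefore $\omega_j$, costs at most $D\,\E\xi^2\le2$. The other vectors $\omega_{j'}$ cost nothing. Apart from the terms $2e^{-J}$, the total is at most $4\,\E X_j$.

\emph{Steps 2 and 3.} Here level $j$ enters $t$ only through one term $\pm\ip px_j/\sigma$. In Step 2, $p$ is $e_i-r_{j,i}$ or $e_i+r_{j-1,i}$. In Step 3 the sum that defines $f$ telescopes, and
\[
p=\one_{j=1}e_i-r_{j-1,i}-r_{j,i}.
\]
By Lemma~\ref{lem:inv} and the triangle inequality, $\|p\|_j\le7\sqrt B$ in both cases. We have
\[
|\Delta|=\frac{|\ip{\theta'}{P_jA_jp}\ip{\theta'}{P_jA_jx}|}{\sigma}\le aY,\qquad a=\frac{8\|p\|_j\|x\|_j}{D\sigma},\quad Y=\frac{D(\xi_1^2+\xi_2^2)}{16},
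\]
where each of $\xi_1,\xi_2$ is distributed as $\xi$. By \eqref{eq:D}, $a\le1/2$. By \eqref{eq:sphere} and Cauchy--Schwarz, $\E e^Y\le2$. So $\E e^{|\Delta|}\le2$ and $\E\Delta^2e^{|\Delta|}\le6a^2$, and the coin costs at most
\[
C\phi(t)\|p\|_j^2/(D\sigma)^2+2e^{-J}.
\]
The expected sum of $\phi(t)\|p\|_j^2$ over these coins equals the expected sum of $\|p\|_j^2$ over those that fire. The latter sum is at most $2B(M_{j-1}+M_j)$ for Step 2, and at most $3(BR\,\one_{j=1}+W_{j-1}+W_j)$ for Step 3.

Coins that do not involve level $j$ cost at most $e^{-J}$. There are at most $5JT+3D^2$ coins in all, and $2e^{-J}(5JT+3D^2)\le2^{-J}$ when $C_2$ is large.
\end{proof}

\subsection{Bounding drops and corrections}

\begin{lemma}\label{lem:drop}
$\E X_j\le\ell_j/8$.
\end{lemma}
\begin{proof}
Let $Z=\sum\bigl(\frac D4\ip{\omega_j}{A_jz}^2-1\bigr)$, summed over the drops triggered by level $j$. The vectors $\omega_j$ in this sum are orthonormal. So under the decoupled law, given $\Pi$, the variables $\sqrt D\ip{\omega_j}{A_jz}$ are independent centered Gaussians of variance at most $1$. It follows that $\E e^Z\le1$ under that law. By (I1) and \eqref{eq:MI}, $\E Z\le D\ell_j$.

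In the true execution, $\ip{\omega_j}{A_jz}=\|z\|_j\ip{\omega_j}y$. Taking expectations over $g$ alone,
\[
1=\bigl(\E\ip{y+g}y\bigr)^2\le\E\|y+g\|^2\cdot\E\ip{\omega_j}y^2\le2\,\E\ip{\omega_j}y^2.
\]
By Lemma~\ref{lem:inv}, each term of $Z$ therefore has conditional mean at least $DB/(8e^2)-1\ge8D$. Hence $\E Z\ge8D\,\E X_j$.
\end{proof}

\begin{lemma}\label{lem:corr}
For $j<J$ we have $\E M_j\le16B\alpha^{-2}(\ell_j+\ell_{j+1})$ and $\E W_j\le16L(\ell_j+\ell_{j+1})$.
\end{lemma}
\begin{proof}
For each key $i$, let $t_i$ be any time determined by $\Pi$. Let $M_{j,i}$ count the corrections of $r_{j,i}$ up to $t_i$, and let $W_{j,i}$ be the value of $\|r_{j,i}\|_j^2+\|r_{j,i}\|_{j+1}^2$ at $t_i$. We claim that
\begin{equation}\label{eq:claim}
\E\sum_i\bigl(\gamma\alpha M_{j,i}+\tfrac12W_{j,i}\bigr)\le8(\ell_j+\ell_{j+1}).
\end{equation}
The first bound of the lemma follows by taking every $t_i$ to be the end of the execution. For the second, take $t_i$ to be the time of the $l$th answer $\top$ for key $i$, or $0$ if there is none, and sum over $l\le L$.

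To prove \eqref{eq:claim}, list the directions dropped from $P_j$ in order, and extend them by a fixed rule to an orthonormal basis $\omega^1,\dots,\omega^D$. Put $g_s=\sqrt D A_j^\top\omega^s$, and define $g'_s$ in the same way for level $j+1$. Let $r_i^s(t)$ be the value of $r_{j,i}$ at time $t$, or at the $s$th drop if that drop occurs earlier. Consider
\[
V_i(t)=\frac1D\sum_{s=1}^D\Bigl(\ip{g_s}{e_i-r_i^s(t)}^2+\ip{g'_s}{e_i+r_i^s(t)}^2\Bigr).
\]
At any time, the terms of the directions that have not been dropped sum to $\Psi_{j,i}$, and the other terms no longer change. So Lemma~\ref{lem:inv} gives $\gamma\alpha M_{j,i}\le V_i(0)-V_i(t_i)$. Similarly,
\[
W_{j,i}\le\frac1D\sum_s\bigl(\ip{g_s}{r_i^s(t_i)}^2+\ip{g'_s}{r_i^s(t_i)}^2\bigr).
\]
Let $H_s$ be the $n\times n$ matrix whose $i$th column is $r_i^s(t_i)$. Expanding the squares and summing over $i$, the sum in \eqref{eq:claim} is at most $\frac1D\sum_sZ_s$, where
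\[
Z_s=2g_s^\top H_sg_s-2{g'_s}^\top H_sg'_s-\tfrac12\|H_s^\top g_s\|^2-\tfrac12\|H_s^\top g'_s\|^2.
\]

Now take the decoupled law of $(A_j,A_{j+1})$ and $\Pi$, and condition on $\Pi$. The matrices $H_s$ are then fixed, and all $g_s,g'_s$ are independent standard Gaussian vectors. For a given $s$, so are $u=(g_s+g'_s)/\sqrt2$ and $w=(g_s-g'_s)/\sqrt2$. In these variables,
\[
Z_s=Y(u,w)+Y(w,u),\qquad Y(u,w)=2\ip{H_s^\top u}w-\tfrac12\|H_s^\top u\|^2.
\]
Integrating over $w$ first gives $\E e^{Y(u,w)/4}=1$. By Cauchy--Schwarz, $\E e^{Z_s/8}\le1$, and by independence $\E e^{\sum_sZ_s/8}\le1$. Thus (I1) and \eqref{eq:MI} give $\E\sum_sZ_s\le8D(\ell_j+\ell_{j+1})$ under the true law, which proves \eqref{eq:claim}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:monitor}}

Substitute Lemmas~\ref{lem:drop} and~\ref{lem:corr} into Lemma~\ref{lem:leak}, and move the resulting term $\ell_j/2$ to the left. This gives
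\[
\ell_j\le\frac{C}{(D\sigma)^2}\Bigl(R\,\one_{j=1}+(L+\alpha^{-2})(\ell_{j-1}+\ell_j+\ell_{j+1})\Bigr)+2^{1-J}.
\]
Let $\eta=1/(400B)$. By \eqref{eq:D}, when $C_1$ is large,
\[
\ell_j\le\eta D\,\one_{j=1}+\tfrac18(\ell_{j-1}+\ell_j+\ell_{j+1})+2^{1-J}.
\]
The finite sum $\Sigma=\sum_j2^j\ell_j$ therefore satisfies $\Sigma\le2\eta D+\frac7{16}\Sigma+4$. Hence $\Sigma\le5\eta D$.

\paragraph{Expiry.} We have $\sum_j\ell_j\le\frac52\eta D$. Lemmas~\ref{lem:drop} and~\ref{lem:corr} now give $\E\sum_jX_j\le D/8$ and $\E\sum_jM_j\le D/(5\alpha^2)\le D^2/4$. By Markov's inequality the copy expires with probability at most $1/2$.

\paragraph{Accuracy.} Consider the event that
\begin{equation}\label{eq:top}
|\ip{e_i}x_J-\pi x[i]|\le\varepsilon/8\quad\text{in Step 3 of every call.}
\end{equation}
Under the decoupled law of $A_J$ and $\Pi$, given $\Pi$, the number $D\ip{e_i}x_J$ is a sum of $\pi D$ independent copies of $g[i]\ip gx$ with $g$ standard Gaussian. By Bernstein's inequality, \eqref{eq:top} then fails with probability at most $2Te^{-c\varepsilon^2D}$. Also $I(A_J;\Pi)\le D\ell_J\le2^{-J}D^2$. So under the true law \eqref{eq:top} fails with probability at most
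\[
2Te^{-c\varepsilon^2D}+2^{-J/2}D\le\frac{\beta}{2J}.
\]

Suppose that \eqref{eq:top} holds. Lemma~\ref{lem:inv} gives $|f-\pi x[i]|\le\varepsilon/8+3(J-1)\alpha\le\varepsilon/2-\alpha$. An answer $\top$ implies $f\ge\pi\tau-\alpha$, and an answer $\bot$ implies $f\le\pi\tau+\alpha$. Since $\pi\ge1/2$, no answer is wrong.

\paragraph{All copies.} Given the history before it is first used, each copy has fresh matrices and faces a legal caller. So the probability that all copies expire or some answer is wrong is at most $2^{-J}+\beta/2\le\beta$. \qed

\section{Proofs for the robust threshold estimator}

\subsection{Correctness with a valid scale}

\begin{lemma}\label{lem:peel}
Let $v$ belong to a bounded sequence and let $\rho$ be valid for $v$. Until the monitor gives a wrong answer, every call of Algorithm~2 has $\|x\|\le1$, only suspects receive $\top$, and each key receives at most one $\top$ per stage. If no answer is wrong, then $K$ is correct and $\|v-\hat v\|_\infty\le2\rho$.
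\end{lemma}
\begin{proof}
Let $H=\{i:|v[i]|>\rho\}\subseteq\susp(v)$. We show that at the start of each stage, $\hat v$ is supported on $H$ and $\|v-\hat v\|_\infty\le4h$. This holds initially because $2^S\rho\ge U$.

Assume that it holds at the start of a stage. The keys in $H$ contribute at most $2\kappa k(4h)^2$ to $\|v-\hat v\|^2$. The other keys contribute at most $\kappa k\rho^2+\|v_{\tail[\kappa k]}\|^2\le2\kappa k\rho^2$. So $\|x\|\le1$.

An answer $\top$ implies $s(v-\hat v)[i]\in[\frac54h,4h]$ at the start of the stage. This forces $i\in H$, and it can hold for only one sign $s$. After the update, the error in coordinate $i$ is at most $2h$. If both answers for $i$ are $\bot$, the error is at most $\frac74h$. This proves the invariant for the next stage, and it gives error at most $2\rho$ at the end.

A heavy hitter has $|v[i]|>\max\{\nu_k(v),\frac1{2U}\}\ge2\rho$, so it belongs to $K$.
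\end{proof}

Regard the analyst, the source of the scales, and Algorithm~2 together as one caller. For the analysis, stop this caller after the first wrong answer, and before any input that violates boundedness or has an invalid scale. By Lemma~\ref{lem:peel} this caller is legal for the limits $L'$ and $R'$. Theorem~\ref{thm:monitor}, with failure probability $\beta/2$, now proves Theorem~\ref{thm:upper} for the calibrated game.

\subsection{Removing the assumption}\label{sec:scale}

We compute scales from a separate sketch and protect its rows by differential privacy (DP), as in \cite{HKMMS,CLNSSS}. We need two published results.

\begin{theorem}[target charging~\cite{CL}]\label{thm:tct}
Consider an adaptive sequence of $\varepsilon_0$-DP computations, $\varepsilon_0\le1$, each with a designated null outcome. Halt it after $N_0$ outcomes that are not null. For every $\delta\in(0,1)$, the sequence of outcomes is $\bigl(O(\varepsilon_0\sqrt{N_0\log(1/\delta)}+N_0\varepsilon_0^2),\ \delta+e^{-\Omega(N_0)}\bigr)$-DP.
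\end{theorem}

\begin{theorem}[generalization~\cite{BNSSSU}]\label{thm:gen}
Let $\varepsilon_1<1/3$, $\delta<\varepsilon_1/4$, and $d_0\ge\varepsilon_1^{-2}\log(4\varepsilon_1/\delta)$. If an $(\varepsilon_1,\delta)$-DP algorithm on $d_0$ i.i.d.\ samples outputs a predicate, then its empirical and true means differ by at least $18\varepsilon_1$ with probability less than $\delta/\varepsilon_1$.
\end{theorem}

The additional sketch has $d_0$ independent rows $\mu$. Each entry $\mu[i]$ is independently standard Gaussian with probability $1/(200k)$, and $0$ otherwise. Such rows were used for tail estimation in \cite{NS}. Let $G_v(\rho)=\Pr[|\ip\mu v|>\rho]$.

\begin{lemma}\label{lem:scale}
Let $\rho>0$. If $\rho\ge\nu_k(v)/4$ then $G_v(\rho)\le0.1$. If $\rho\le\nu_{\kappa k}(v)$ then $G_v(\rho)\ge0.75$.
\end{lemma}
\begin{proof}
The row meets one of the $k$ largest entries with probability at most $1/200$. The tail contributes variance $\nu_k(v)^2/200$. So in the first case Chebyshev's inequality gives $G_v(\rho)\le17/200$.

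In the second case $\sum_i\min\{v[i]^2/\rho^2,1\}\ge\kappa k$. Indeed, either $\kappa k$ entries have magnitude at least $\rho$, or every entry of $v_{\tail[\kappa k]}$ is smaller than $\rho$ and the tail supplies the sum. Restricted to the support of $\mu$, the sum has mean at least $50$ and variance at most its mean. So it is at least $25$ with probability at least $0.92$. Given such a support, $\ip\mu v$ is Gaussian with variance at least $25\rho^2$, and exceeds $\rho$ in magnitude with probability at least $0.84$.
\end{proof}

For each input, we estimate $G_v$ at the points $2^s/(4U)$, $0\le s\le S$. Each estimate is the empirical fraction plus Laplace noise of scale $1/(20\ln(4m(S+1)/\beta))$. We let $\rho$ be the least point whose estimate is at most $0.4$, or the last point if there is none. If all estimates are within $0.25$ of the truth, then $\rho$ is valid by Lemma~\ref{lem:scale}. The choice of $\rho$ is $\varepsilon_0$-DP in the rows, with $\varepsilon_0=\Ot(1/d_0)$.

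Fix the matrices of the monitor and the randomness of the analyst. Treat the choice of $\rho$, followed by the run of Algorithm~2, as one $\varepsilon_0$-DP computation. Its outcome is null if no coin of the monitor fires. Otherwise its outcome is $\rho$ together with the monitor's transcript for this input. After a null outcome the output is $\hat v=0$ and the state of the monitor is unchanged, whatever $\rho$ was. So the outcomes determine the subsequent inputs and states.

Halt after $N_0=N+2JD^2$ outcomes that are not null. By Theorem~\ref{thm:tct}, some $d_0=\Ot(\sqrt{N_0})=\Ot(\sqrt N+D)$ makes this process $(0.01,\delta)$-DP with $\delta=\beta/(400m(S+1))$. Apply Theorem~\ref{thm:gen} to each of the at most $m(S+1)$ predicates. With probability at least $1-\beta/2$, all empirical fractions are within $0.18$ of the truth and all noise values have magnitude at most $0.05$. Then all scales computed before halting are valid.

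While the sequence is bounded, the scales are valid, and no answer is wrong, at most $N$ inputs receive a $\top$. Fewer than $2JD^2$ inputs cause a drop or a correction. So the halting rule is not reached. The scale sketch is independent of the monitor's matrices, so the argument of the previous subsection applies. A union bound completes the proof of Theorem~\ref{thm:upper}. \qed

\section{A Robust Stable Estimator}

When consecutive inputs are similar, we can reuse earlier estimates. In the calibrated game, define the \emph{weight flip number} $\lambda_i$ as the least number of changes in a sequence $a_0=0,a_1,a_2,\dots$ with $|v_q[i]-a_q|\le\rho_q/40$ for all $q$.

\begin{theorem}\label{thm:stable}
In the calibrated game, $\Ot(k+\sqrt{kL}+(kR)^{1/3})$ measurements give the guarantee of Theorem~\ref{thm:upper} with the conditions on suspects replaced by $\max_i\lambda_i\le L$ and $\sum_i\lambda_i\le R$.
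\end{theorem}
\begin{proof}
For each $h=2^s/(16U)$, $0\le s\le S+2$, keep a vector $u_h\in h\mathbb Z^n$, initially $0$. For the largest $h$, put $u_{2h}=0$. On an input $(v,\rho)$, process the values $h\ge\rho/4$ in decreasing order, and restore $\|v-u_h\|_\infty\le\frac34h$ as follows.

We already have $\|v-u_{2h}\|_\infty\le\frac32h$. Hence $u_{2h}[i]=0$ whenever $|v[i]|<h/2$, and so $|(v-u_{2h})[i]|\le\min\{\frac32h,3|v[i]|\}$. Splitting off the $\kappa k$ largest entries of $v$ shows that $x=(v-u_{2h})/(13h\sqrt{\kappa k})$ has norm at most $1$. Calls on $\pm x$ with $\varepsilon=1/(260\sqrt{\kappa k})$ can therefore compare $v[i]$ with any known number, to accuracy $h/20$.

For each $i$, first clip $u_h[i]$ to the interval $u_{2h}[i]\pm2h$. Then, for $s=+1,-1$, add $sh$ to $u_h[i]$ as long as the monitor reports $s(v[i]-u_h[i])\ge0.7h$. This restores the bound using at most three answers $\top$.

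Fix $i$ and $h$, and consider a period in which $a_q$ has a constant value $a$. Every input of this period that processes $h$ has $|v[i]-a|\le0.1h$. After the first such input, $|u_h[i]-a|\le0.85h$. From then on $|u_h[i]-u_{2h}[i]|<3h$ before clipping, so clipping has no effect. A further $\top$ requires $s(a-u_h[i])\ge0.55h$ and leaves $|u_h[i]-a|\le0.45h$, so it occurs at most once. In the initial period, where $a=u_h[i]=0$, none occurs. Thus key $i$ receives at most $4(S+3)\lambda_i$ answers $\top$, and Theorem~\ref{thm:monitor} applies as before.

The last $h$ processed is less than $\rho/2$. We return the entries of $u_h$ of magnitude above $\frac32\rho$. These include every key with $|v[i]|>2\rho$ and only keys with $|v[i]|>\rho$, and the error in each coordinate is at most $2\rho$.
\end{proof}

\section{Attack Strategy and Proof of Theorem~\ref{thm:lower}}

We may assume that $d\le n$ and that $A$ has orthonormal rows, since the original sketch can be computed from such a sketch. The attacker replaces any output of size above $2\kappa k$ by $\emptyset$.

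Call a vector $z$ \emph{flat} if $\frac12\le\|z\|\le\frac32$ and $\|z\|_\infty\le1/(8\sqrt{\kappa k})$. Let $v$ be obtained from a flat $z$ by adding weights to at most $k$ \emph{probe} keys. Then
\[
\tfrac14\le\|v_{\tail[\kappa k]}\|\le\|v_{\tail[k]}\|\le\tfrac32.
\]
Consequently, only probes with nonzero added weight can be suspects, a probe with added weight $w_*=2/\sqrt k$ is heavy, and $\rho=1/(10\sqrt k)$ is a valid scale. In the calibrated game the attacker always supplies this constant scale.

For each attack we list properties that hold with probability at least $0.99$, whatever the outputs are, and that make the sequence $(L,R,N)$-bounded. The \emph{good event} is that these properties hold and all outputs are correct. It has probability at least $0.89$.

We use the following form of the correlation identity of \cite{CNSS,ACS}.

\begin{lemma}\label{lem:stein}
Let $g$ be a standard Gaussian vector and $b$ a fixed vector. Let $\psi\in\{0,1\}$ be a randomized function of $g+wb$, with mean $p(w)$. If $w$ is uniform on $[0,\bar w]$, then $\E[\psi\ip bg]=(p(\bar w)-p(0))/\bar w$.
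\end{lemma}
\begin{proof}
Differentiating the Gaussian density gives $p'(w)=\E[\psi\ip bg\mid w]$. Integrate over $w$.
\end{proof}

\paragraph{The term $k\log n$.} This is the standard argument of \cite{PW}. Query $z+w_*e_i$, with $i$ uniform and $z\sim\cN(0,I/n)$, which is flat with probability at least $0.99$. Then
\[
I(i;Av\mid A)\le\tfrac n2w_*^2\,\E\|Ae_i\|^2=2d/k.
\]
On the good event, a list of at most $2\kappa k$ keys contains $i$. Fano's inequality gives $2d/k\ge0.89\ln\frac n{2\kappa k}-\ln2$. Hence $d\ge\frac14k\ln n$.

\subsection{The cubic attack}

We may assume $R\ge k^2$, since otherwise $(kR)^{1/3}\le k$. The attack has $\lfloor R/s\rfloor\le N$ rounds with $s=\lceil R/N\rceil\le k$ probes each. So it uses between $R/2$ and $R$ probes. Let $M=C_3d$ and $\eta=1/(C_4\sqrt{RM}\ln n)$, for large constants $C_3$ and $C_4$.

\paragraph{Attack description.} The attacker keeps a matrix $F\in\R^{n\times M}$. Its initial value $F_0$ has independent $\cN(0,1/(nM))$ entries. Each round is as follows.
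\begin{enumerate}
\item Draw $g\sim\cN(0,I_M)$, uniform keys $i_1,\dots,i_s$, and fair bits $\chi_1,\dots,\chi_s$, all independently. Let $w_l=w_*$ if $\chi_l=0$, and draw $w_l$ uniformly from $[0,w_*]$ if $\chi_l=1$.
\item Query $Fg+\sum_lw_le_{i_l}$, and set $\psi_l=\chi_l\one\{i_l\in K\}$.
\item Draw independent $\zeta_l\sim\cN(0,1)$, and set $F\gets F+\eta\sum_l(\psi_l+\zeta_l)e_{i_l}g^\top$.
\end{enumerate}

Since $M\ge\frac14C_3\ln n$ and $n\ge(CkR)^3$, the following hold with probability at least $0.99$. All probes are distinct. Every $|\zeta_l|$ is $O(\sqrt{\ln n})$. The vectors $g$ of different rounds have inner products $O(\sqrt{M\ln n})$. Every $F_0g$ has norm in $[\frac34,\frac54]$ and entries $O(\sqrt{\ln n/n})$.

In that case $(F-F_0)g$ has at most $R$ nonzero entries, each of magnitude $O(1/(C_4\sqrt R))$. So every $Fg$ is flat, and the sequence is $(1,R,N)$-bounded.

\paragraph{Analysis.} The variables $\zeta_l$ ensure that the second-order terms of the update do not work against the attacker.

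\begin{lemma}\label{lem:gain}
Let $b_1,\dots,b_s\in\R^d$ with $s\le d$. Let $g\sim\cN(0,I_d)$, and let $\psi_l\in\{0,1\}$ have any joint distribution with $g$. Let $\zeta_l$ be standard Gaussians, independent of each other and of $(g,\psi)$. Put $b=\sum_l(\psi_l+\zeta_l)b_l$ and $t=\ip bg$. If $M'\ge Cd$, then
\[
\E\ln\bigl((1+t)^2+M'\|b\|^2\bigr)\ge\min\{1,2\,\E t\}.
\]
\end{lemma}
\begin{proof}
Let $V=\sum_l\|b_l\|^2$ and $Y=M'\|b\|^2$. By Anderson's inequality, $\|b\|^2$ stochastically dominates $\|\sum_l\zeta_lb_l\|^2$. The latter is $V$ times a convex combination of $\chi^2_1$ variables. By concavity of the logarithm, $\E\ln Y\ge\ln(M'V)+\E\ln\chi_1^2\ge\ln(M'V)-2$. This proves the lemma if $M'V\ge e^3$.

Suppose that $M'V<e^3$. The same domination and the Paley--Zygmund inequality give $\Pr[\|b\|^2\ge V/2]\ge1/12$. So $\E\min\{Y,1\}\ge M'V/(12e^3)$. We claim that, pointwise,
\begin{equation}\label{eq:point}
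\ln\bigl((1+t)^2+Y\bigr)\ge2t+\tfrac14\min\{Y,1\}-t^2\bigl(5+4\|g\|^2/M'\bigr).
\end{equation}
If $|t|\le\frac12$, the left side is at least $2t-2t^2+\ln(1+4Y/9)$, which suffices. If $|t|>\frac12$, apply Cauchy--Schwarz to $1=(1+t)-\ip bg$ to get $(1+t)^2+Y\ge(1+\|g\|^2/M')^{-1}$. The left side is then at least $-4t^2\|g\|^2/M'$, and $2t+\frac14\le5t^2$. This proves \eqref{eq:point}.

Finally, $\E_\zeta\,t^2\le(s+1)\sum_l\ip{b_l}g^2$. So the subtracted term in \eqref{eq:point} has mean at most $(s+1)V(5+4(d+2)/M')\le12dV$. For large $C$ this is at most $\frac14\E\min\{Y,1\}$.
\end{proof}

Our potential is $\Phi=\ln\det(AFF^\top A^\top)$. Fix a round, and condition on $A$, the history, and the keys $i_l$. The matrix $AF$ almost surely has rank $d$. Write $g=g_\parallel+g_\perp$, where $g_\parallel$ is the projection of $g$ onto the row space of $AF$. In that space define
\[
b_l=\eta(AF)^+Ae_{i_l},\qquad b=\sum_l(\psi_l+\zeta_l)b_l,\qquad t=\ip b{g_\parallel}.
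\]
The update replaces $AF$ by $AF(I+bg^\top)$. By the matrix determinant lemma, $\Phi$ increases by
\[
\ln\bigl((1+t)^2+\|g_\perp\|^2\|b\|^2\bigr).
\]

The estimator sees only $AF(g_\parallel+\sum_lw_lb_l/\eta)$. So $\|g_\perp\|^2\sim\chi^2_{M-d}$ is independent of $(b,t)$. For $a,a'\ge0$ the function $x\mapsto\ln(a+a'/x)$ is convex, and $\E\|g_\perp\|^{-2}=1/M'$ with $M'=M-d-2$. By Jensen's inequality and Lemma~\ref{lem:gain}, the expected increase is at least $\min\{1,2\,\E t\}$.

Let $p_l(w)$ be the conditional probability that $i_l\in K$ when $w_l$ is set to $w$. Lemma~\ref{lem:stein} gives
\[
2\,\E t=\frac\eta{w_*}\sum_l\bigl(p_l(w_*)-p_l(0)\bigr)\le\frac{\eta s}{w_*}\le1,
\]
where the last step uses $R\ge k^2$ and $M\ge k$. So the expected increase is at least $2\,\E t$.

Now remove the conditioning. When $w_l=0$ the output is independent of $i_l$, so $\E p_l(0)\le2\kappa k/n$. The value $w_l=w_*$ is used with probability $1/2$, and then $i_l\in K$ on the good event. So $\E p_l(w_*)\ge0.78$. Summing over at least $R/2$ probes, $\E\Phi$ increases in total by at least $\eta R\sqrt k/8$.

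On the other hand, the initial determinant is $(nM)^{-d}$ times a product of $\chi^2$ variables, each with more than $M-d$ degrees of freedom. So initially $\E\Phi\ge-d\ln(nM)$. At the end, $\E\Phi\le d\ln\E\|F\|_F^2=O(d\ln n)$, since $\E\|F\|_F^2=O(R)$ by the triangle inequality. Therefore $\eta R\sqrt k=O(d\ln n)$, which says that $kR=O(d^3\ln^4n)$.

\subsection{The quadratic attacks}

The two remaining terms are analogues of the bound of \cite{CS}. We give a short direct proof. The attacker draws a unit vector $u$ with $\E uu^\top=I/n$, and learns a short vector $x$ whose sketch cancels that of $u$. The attack has $T$ rounds. Let $\eta=1/(20\sqrt T)$, and start with $x=0$.

In round $q$, draw $z\sim\cN(0,I/n)$. Let $w$ be $0$, $\bar w$, or uniform on $[0,\bar w]$, each with probability $1/3$. Make the query and read the bit $\psi$ given in the table. If $w$ was drawn uniformly, set $x\gets x+\eta\psi z$.
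\begin{center}
\begin{tabular}{llllll}
\toprule
&$T$&$u$&$\bar w$&query&$\psi$\\
\midrule
(a)&$L$&$e_i$, with $i$ uniform&$w_*$&$z+w(u-x)$&$\one\{i\in K\}$\\
(b)&$N$&uniform in $\{\pm n^{-1/2}\}^n$&$1000$&$z+w(u-x)+w_*e_q$&$\one\{q\notin K\}$\\
\bottomrule
\end{tabular}
\end{center}

With probability at least $0.99$, the matrix of all the vectors $z$ has operator norm at most $2$ and entries $O(\sqrt{\ln n/n})$, and each $z$ has norm at most $1.1$ and distance at least $0.9$ from the line spanned by the current $u-x$. Then $\|x\|\le0.1$ and $\|x\|_\infty=O(\sqrt{T\ln n/n})$ throughout.

In (a) the vector $z-wx$ is flat. So the sequence is $(L,L,L)$-bounded, also in the calibrated game. In (b) the vector $z+w(u-x)$ meets the conditions for flatness except for the upper bound on its norm. So only key $q$ can be a suspect, and the sequence is $(1,N,N)$-bounded. Key $q$ is heavy when $w=0$. When $w=1000$ we have $\nu_{\kappa k}\ge7/\sqrt k$, so it is not a suspect.

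In both attacks, on the good event, $\psi=0$ when $w=0$ and $\psi=1$ when $w=\bar w$. Let $p(w)$ be the mean of $\psi$ given $A$, $u$, the history, and $w$. Then in every round $\E[p(\bar w)-p(0)]\ge1-3\cdot0.11\ge\frac12$.

Put $b=\sqrt nA(u-x)$ and $g=\sqrt nAz\sim\cN(0,I_d)$. An update replaces $b$ by $b-\eta\psi g$. By Lemma~\ref{lem:stein}, each round changes $\E\|b\|^2$ by at most $-\eta/(3\bar w)+\eta^2d$. Initially $\E\|b\|^2=d$. Hence
\[
0\le d-\frac{\sqrt T}{60\,\bar w}+\frac d{400}.
\]
This gives $d=\Omega(\sqrt{kL})$ in (a) and $d=\Omega(\sqrt N)$ in (b), and completes the proof of Theorem~\ref{thm:lower}. \qed

\end{document}
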